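\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{introthm}{Theorem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\labelenumi}{\roman{enumi})}

\def\rq#1{\widehat{#1}}
\def\b#1{\overline{#1}}
\def\CC{{\mathbb C}}
\def\KK{{\mathbb K}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\Pic{{\rm Pic}}
\def\Supp{{\rm Supp}}
\def\Spec{{\rm Spec}}
\def\gr{{\rm gr}}

\title[Embeddings of codimension one]%
{Embeddings of codimension one \\ into rational varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14E25, 14C20, 14M20, 14M25}

\begin{document}

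\begin{abstract}
We show that every smooth variety of dimension $n$ is a closed
hypersurface in a smooth variety containing affine $(n+1)$-space as a
dense open subset. The construction works in any characteristic and
preserves quasiprojectivity, $k$-divisoriality and torus actions. In
characteristic zero it follows that every smooth projective variety is
a hypersurface in a smooth projective rational variety. The tool is a
dilatation of an affine conoid. For smooth toric ambient spaces the
optimal dimension is $2n+1$ instead, and we determine all smooth
complex toric varieties that contain every smooth projective variety
of a given dimension $n \ge 2$.
\end{abstract}

\maketitle

\section*{Introduction}

An ambient space is useful if it is simple and if it is small. For a
smooth projective variety $X$ of dimension $n$, the classical
compromise is $\PP^{2n+1}$. Projecting further, one arrives at a
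hypersurface in $\PP^{n+1}$, but this is in general only a singular
birational model of $X$. In fact, by Van de Ven~\cite{VdV}, an abelian
variety of dimension $n \ge 3$ does not even fit into $\PP^{2n}$.

For varieties that are not quasiprojective, toric varieties take over
the role of projective space. This was discovered by
W\l odarczyk~\cite{Wl}, and the case of smooth ambient spaces was
settled by Hausen~\cite{Ha}. Call a variety {\it $k$-divisorial} if
any $k$ of its points lie in an affine open set whose complement is
the support of an effective Cartier divisor. For $k=1$ these are the
{\it divisorial} varieties of Borelli~\cite{Bo}, which include all
smooth ones. According to~\cite{Ha}, a variety embeds into a smooth
toric variety if and only if it is $2$-divisorial. Moreover, the
ambient space can be made to inherit $k$-divisoriality and, for normal
varieties, the action of a connected linear group. These constructions
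do not bound the dimension of the ambient space in terms of $n$.

We ask how small the ambient space can be if one retains two basic
features of a smooth complete toric variety: it is smooth, and it
contains an affine space as a dense open subset. It turns out that a
single extra dimension suffices (see Theorem~\ref{hyper} and
Corollary~\ref{completecor}):

\begin{introthm}\label{thm1}
Let $X$ be a smooth variety of dimension $n$ over an algebraically
closed field $\KK$.
\begin{enumerate}
\item $X$ is a closed hypersurface in a smooth variety $Z$ containing
  $\KK^{n+1}$ as a dense open subset. If $X$ is quasiprojective or
  $k$-divisorial, then $Z$ can be chosen with the same property.
\item If $X$ is complete and $\KK$ has characteristic zero, then $Z$
  can be chosen in addition complete.
\end{enumerate}
\end{introthm}

In particular, every smooth complex projective variety is isomorphic
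to a divisor in a smooth projective rational variety. For curves this
is elementary: one blows up the singular points of a plane model. In
higher dimension, an embedded resolution of a hypersurface model
yields only some variety birational to $X$, and the point is to obtain
$X$ itself. Our proof of~i) does not use resolution of singularities.
It also respects the action of a torus on $X$, which then extends to
an action on $Z$ that is linear on $\KK^{n+1}$.

Behind Theorem~\ref{thm1} stands a general principle. Once birational
changes of the ambient space are allowed, embeddability of a smooth
variety depends only on its function field (see
Corollaries~\ref{birat} and~\ref{completecor}):

\begin{introthm}\label{thm2}
Let $X$ and $Y$ be smooth varieties, and suppose that $X$ is
birational to a subvariety of $Y$. Then $X$ is a closed subvariety of
a smooth variety $Z$ birational to $Y$. In characteristic zero, $Z$
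can be chosen projective if $X$ is projective.
\end{introthm}

The method applies to singular varieties as well. Every divisorial
variety is a Cartier divisor in a variety containing $\KK^{n+1}$, and
for quasiprojective varieties with isolated complete intersection
singularities, the tangent spaces give the only obstruction to a
smooth rational ambient space of a given dimension $m>n$ (see
Corollary~\ref{isolated}).

Smooth toric ambient spaces behave quite differently. Sankaran~\cite{Sa2}
showed that a smooth projective rationally connected threefold over
$\CC$ contains every smooth projective curve. Banks, Coskun and
Tucker~\cite{BCT} ask which normal projective toric varieties contain
every smooth projective surface. We answer this for smooth toric
varieties, and for embedded varieties of any dimension $n \ge 2$; the
case of singular toric varieties remains open. We prove (see
Theorem~\ref{universal}):

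\begin{introthm}\label{thm3}
Let $Y$ be a smooth complex toric variety and $n \ge 2$. Then $Y$
contains every smooth projective variety of dimension $n$ if and only
if the fan of some orbit closure of $Y$ has a set $S$ of rays such
that
\begin{enumerate}
\item any $n$ or fewer rays of $S$ span a cone of that fan,
\item the convex cone generated by $S$ is a linear space of dimension
  at least $2n+1$.
\end{enumerate}
\end{introthm}

The proof exhibits abelian varieties of dimension $n$ that lie in no
smooth toric variety of dimension at most $2n$. It builds on the use
of the double point formula in~\cite{VdV} and, for abelian surfaces in
toric fourfolds, in~\cite{Sa1}.

Three known ideas enter the proof of Theorem~\ref{thm1}. Small open
subsets of $X$ are closed hypersurfaces of $\KK^{n+1}$, see
Jelonek~\cite{Je}. The affine conoids of~\cite{Ha} translate the
problem of extending such an embedding to all of $X$ into a problem on
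graded rings. To these rings we apply a dilatation, also called an
affine modification, see~\cite{KZ} and~\cite{DMS}. Our main
observation is that a dilatation of high order removes all unwanted
singularities at infinity, while the resulting quotient is separated
and as close to being quasiprojective as $X$ is.

Section~\ref{extend} contains this construction. In
Section~\ref{hypersurfaces} we derive the embedding theorems, and in
Section~\ref{complete} we pass to complete ambient spaces.
Section~\ref{toric}, which is independent of the others, treats toric
ambient spaces.

\section{Extending an embedding across a divisor}\label{extend}

In this section we start with an embedding of an affine open subset $U
\subset X$ into an affine variety $W$, and we enlarge $W$ to an
ambient space for the whole of $X$.

The ground field $\KK$ is algebraically closed. Varieties are
irreducible and separated, whereas prevarieties need not be separated.
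For a function or a section $h$ of a line bundle on $X$, we denote by
$X_{h}$ the set where $h$ does not vanish. Numbers of statements
in~\cite{Ha} refer to the arXiv version.

\begin{definition}
A {\it frame} on a variety $X$ is a tuple $(D_{0}, \ldots, D_{r})$ of
effective Cartier divisors such that the sets $X_{i} := X \setminus
\Supp(D_{i})$ are affine, cover $X$, and all contain $X_{0}$. We call
$X_{0}$ the {\it core} of the frame. A line bundle {\it belongs} to
the frame if it is isomorphic to some $\OO_{X}(\sum a_{i}D_{i})$ with
$a_{i} \in \ZZ$.
\end{definition}

\begin{theorem}\label{extension}
Let $(D_{0}, \ldots, D_{r})$ be a frame on $X$ with core $U$. Suppose
that $U$ is a closed subvariety of codimension $c \ge 1$ in an affine
variety $W$, and that its ideal is generated by $c$ functions $g_{1},
\ldots, g_{c}$. Then there are a divisorial variety $Z$, an effective
Cartier divisor $E$ on $Z$ with $Z \setminus \Supp(E) = W$, and a
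closed embedding $X \subset Z$ extending $U \subset W$, such that:
\begin{enumerate}
\item $E \vert_{X} = D_{0}$, and $X$ is the zero scheme of a section
  of $\OO_{Z}(-NE)^{\oplus c}$ for some $N > 0$.
\item The scheme $2E$ is a vector bundle of rank $c$ over the scheme
  $2D_{0}$. If $W$ is smooth and $X$ is smooth at the points of
  $D_{0}$, then $Z$ is smooth.
\end{enumerate}
Moreover, the following can be arranged simultaneously:
\begin{enumerate}
\setcounter{enumi}{2}
\item Fix $k$. If any $k$ points of $X$ lie in an affine set $X_{h}$,
  where $h$ is a section of a line bundle belonging to the frame, then
  $Z$ is $k$-divisorial. If an ample line bundle belongs to the frame,
  then $Z$ is quasiprojective.
\item If a torus $G$ acts on $X$ and $W$ such that the $D_{i}$ and the
  $g_{l}$ are invariant and $U \subset W$ is equivariant, then both
  actions extend to one action on $Z$.
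\end{enumerate}
\end{theorem}

The proof occupies the rest of the section. We first recall the affine
conoids of~\cite[Section~2]{Ha} in the form we need. Consider the
$\ZZ^{r+1}$-graded ring
$$ R := \bigoplus_{a \in \ZZ^{r+1}}
\Gamma\Bigl(X, \OO_{X}\bigl({\textstyle\sum} a_{i}D_{i}\bigr)\Bigr) T^{a}
\; \subset \; \OO(U)[T_{0}^{\pm 1}, \ldots, T_{r}^{\pm 1}]. $$
It is the ring of functions on a principal bundle $\rq{X} \to X$ for
the torus $H := (\KK^{*})^{r+1}$. The element $T_{i} \in R$ is the
canonical section of $\OO_{X}(D_{i})$. We abbreviate $q := T_{0}$.

If $h \in R$ is homogeneous and $X_{h}$ is affine, then $\rq{X}_{h}$
is affine with coordinate ring $R_{h}$, see~\cite[Lemma~2.5]{Ha}. In
particular, $R_{h}$ is finitely generated, and $R_{q}$ is the above
ring of Laurent polynomials. Let $A \subset R$ be a finitely generated
graded subalgebra containing the $T_{i}$, with $A_{T_{i}} =
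R_{T_{i}}$ for all $i$. Then $\b{X} := \Spec(A)$ contains $\rq{X}$ as
the union of the open sets $\b{X}_{T_{i}}$; it is an {\it affine
conoid} over $X$.

We now lift these data to $W$. Set
$$ B := \OO(W)[T_{0}^{\pm 1}, \ldots, T_{r}^{\pm 1}], $$
and let $\pi \colon B \to R_{q}$ be the restriction map. It is
surjective, with kernel generated by $g_{1}, \ldots, g_{c}$. The
graded subring $\pi^{-1}(R)$ satisfies $\pi^{-1}(R)_{q} = B$. We shall
work with a sufficiently large finitely generated subalgebra of it,
which has to contain two kinds of auxiliary elements.

The first kind records that $X$ is separated. For any $i,j$, the ring
$\OO(X_{i} \cap X_{j})$ is generated by $\OO(X_{i})$ and $\OO(X_{j})$,
and the ideal of $D_{j}$ in $\OO(X_{i})$ generates the unit ideal in
this ring. Hence there is an identity
$$ 1 = \sum_{\alpha} u_{\alpha}v_{\alpha}, \qquad
u_{\alpha} \in \Gamma(X_{i}, \OO_{X}(-D_{j})), \quad
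v_{\alpha} \in \OO(X_{j}). $$
Restrict $u_{\alpha}$ and $v_{\alpha}$ to $U$, and extend them to
functions $\tilde u_{\alpha}$ and $\tilde v_{\alpha}$ on $W$. For a
large $m$, which we fix, the following elements lie in $\pi^{-1}(R)$:
\begin{equation}\label{sepdata}
\tilde u_{\alpha} T_{i}^{m}T_{j}^{-1}, \qquad
\tilde v_{\alpha} T_{j}^{m}, \qquad
p_{ij} := 1 - \sum_{\alpha} \tilde u_{\alpha} \tilde v_{\alpha}.
\end{equation}

The second kind is needed only for~iii). Under the first hypothesis
of~iii), quasicompactness of $X^{k}$ provides finitely many homogeneous
$h_{j} \in R$ such that the $X_{h_{j}}$ are affine and any $k$ points
lie in one of them. Under the second hypothesis, we take finitely many
$h_{j} \in R$ of one common degree such that the $X_{h_{j}}$ form an
affine cover. Let $b_{j}$ be the degree of $h_{j}$, and choose $\tilde
h_{j} \in B$ of degree $b_{j}$ with $\pi(\tilde h_{j}) = h_{j}$.

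Now choose a finitely generated graded subalgebra $B_{0} \subset
\pi^{-1}(R)$ such that, with $A := \pi(B_{0})$, the following
conditions hold:
\begin{itemize}
\item[(a)] $B_{0}$ contains all $T_{i}$ and $g_{l}$, and we have
  $(B_{0})_{q} = B$ and $A_{T_{i}} = R_{T_{i}}$.
\item[(b)] $B_{0}$ contains the elements~(\ref{sepdata}) for all
  $i,j$.
\item[(c)] $B_{0}$ contains all $\tilde h_{j}$ and $g_{l}T^{b_{j}}$,
  and we have $A_{h_{j}} = R_{h_{j}}$.
\end{itemize}
This is possible, because each condition holds as soon as $B_{0}$
contains a certain finite subset of $\pi^{-1}(R)$. In the situation
of~iv), we let $G$ fix the $T_{i}$. Then $\pi^{-1}(R)$ is $G$-stable,
and we enlarge $B_{0}$ so that it is $G$-stable too.

Let $P \subset B_{0}$ be the kernel of $B_{0} \to A$. It is finitely
generated, and $P_{q} = \ker(\pi)$. So $q^{e}P \subset \sum
g_{l}B_{0}$ holds for some $e \ge 0$. Fix $N \ge e+2$ and define the
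dilatation
$$ C := B_{0}[t_{1}, \ldots, t_{c}] \; \subset \; B, \qquad
t_{l} := g_{l}/q^{N}. $$
This is a finitely generated graded domain with $C_{q} = B$. Writing
$I \subset C$ for the ideal generated by the $t_{l}$, we have
\begin{equation}\label{key}
P \; \subset \; q^{2}I.
\end{equation}

\begin{lemma}\label{dilat}
The map $\pi$ induces an isomorphism $C/I \cong A$. Moreover, for
independent variables $\tau_{1}, \ldots, \tau_{c}$, there is an
isomorphism
$$ \psi \colon (A/q^{2}A)[\tau_{1}, \ldots, \tau_{c}] \to C/q^{2}C $$
that is compatible with the maps from $B_{0}$ and sends $\tau_{l}$ to
$t_{l}$.
\end{lemma}

\proof Since $\pi(t_{l}) = 0$, we have surjections $B_{0} \to C/I \to
A$. The first one annihilates $P$ by~(\ref{key}), so the second one is
bijective. Likewise, (\ref{key}) shows that $B_{0} \to C/q^{2}C$
factors through $A/q^{2}A$. This defines $\psi$, and $\psi$ is
surjective.

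For injectivity, consider the natural surjection
$$ A[\tau_{1}, \ldots, \tau_{c}] \to
\gr_{I}(C) = \bigoplus_{\nu \ge 0} I^{\nu}/I^{\nu+1}. $$
As $I$ is a proper ideal in a finitely generated domain, $\gr_{I}(C)$
has dimension $\dim(C) = \dim(A) + c$. The source is a domain of the
same dimension, so the surjection is an isomorphism. In particular,
$q$ is not a zero divisor on $\gr_{I}(C)$, which gives $q^{2}C \cap
I^{\nu} = q^{2}I^{\nu}$ for all $\nu$. Therefore
$$ \gr_{I}(C/q^{2}C) = \gr_{I}(C)/q^{2}\gr_{I}(C) =
(A/q^{2}A)[\tau_{1}, \ldots, \tau_{c}]. $$
Thus the homogeneous part of lowest degree of a nonzero polynomial in
the $\tau_{l}$ has nonzero image in $\gr_{I}(C/q^{2}C)$, and the
polynomial cannot lie in $\ker(\psi)$. \qed

\medskip

Set $\b{Z} := \Spec(C)$, and let $\rq{Z}$ be the union of the open
sets $\b{Z}_{T_{i}}$. The grading defines an action of $H$ on these
varieties. We have $\b{Z}_{q} = W \times H$. By Lemma~\ref{dilat}, the
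zero scheme of $q$ in $\b{Z}$ maps equivariantly to $\b{X}$, and a
point of it lies in $\rq{Z}$ exactly if its image lies in $\rq{X}$.
Hence all points of $\rq{Z}$ have trivial scheme-theoretic stabilizer.

It follows that each $\b{Z}_{T_{i}}$ is a locally trivial $H$-bundle
over an affine variety $Z_{i}$. The $Z_{i}$ glue together to an
irreducible prevariety $Z := \rq{Z}/H$, as in the proof
of~\cite[Lemma~1.6]{Ha}. Homogeneous elements of $C$ are sections of
line bundles on $Z$. Let $E$ be the divisor of the section $q$. Then
$$ W \; = \; Z_{0} \; = \; Z \setminus \Supp(E) \; \subset \; Z_{i}
\qquad \text{for all } i. $$

\begin{lemma}\label{separated}
The prevariety $Z$ is separated.
\end{lemma}

\proof Let $V$ be a valuation ring of the function field of $Z$ with
two centers $z \in Z_{i}$ and $z' \in Z_{j}$. We have to show $z =
z'$. As $Z_{j}$ is affine, it suffices to prove $z \in Z_{j}$.

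By Condition~(b), the functions $\tilde v_{\alpha}$ are regular on
$Z_{j}$, so they belong to $V$. The functions $\tilde u_{\alpha}$ are
regular on $Z_{i}$ and vanish on $Z_{i} \setminus Z_{j}$. Finally,
$p_{ij}$ is an element of degree zero of $P \subset qC$. Hence it is
regular on $Z$ and vanishes along $E$, in particular on $Z_{i}
\setminus Z_{j}$. If $z$ were not in $Z_{j}$, then
$$ 1 = p_{ij} + \sum_{\alpha} \tilde u_{\alpha}\tilde v_{\alpha} $$
would lie in the maximal ideal of $V$, which is absurd. \qed

\medskip

\proof[Proof of Theorem~\ref{extension}]
By Lemma~\ref{separated}, $Z$ is a variety. It is divisorial, because
the affine set $Z_{i}$ is the complement of the divisor of $T_{i}$.
The $t_{l}$ are sections of $\OO_{Z}(-NE)$. By Lemma~\ref{dilat},
their common zero scheme in $\rq{Z}$ is $\rq{X}$. Dividing by $H$, we
obtain the embedding $X \subset Z$ and Assertion~i).

The isomorphism $\psi$ is $H$-equivariant if we give $\tau_{l}$ the
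degree of $t_{l}$. So it identifies $2E$ with a vector bundle of rank
$c$ over $2D_{0}$. Let $\varrho$ be the bundle projection. At a point
$z \in E$, a local equation of $2E$ lies in the square of the maximal
ideal, and the same holds for $2D_{0}$ at $\varrho(z)$. Consequently
$$ \dim T_{z}Z = \dim T_{z}(2E) = \dim T_{\varrho(z)}(2D_{0}) + c =
\dim T_{\varrho(z)}X + c. $$
Since $\dim(Z) = \dim(X) + c$, this proves~ii).

For~iii), consider the homogeneous elements
$$ h := \tilde h_{j} + \sum_{l} \lambda_{l} g_{l} T^{b_{j}} \; \in \;
B_{0}, \qquad \lambda \in \KK^{c}. $$
They all map to $h_{j} \in A$. We claim that $\b{Z}_{h} \subset
\rq{Z}$. Points of $\b{Z}$ with $q \ne 0$ lie in $\rq{Z}$ anyway. A
point of $\b{Z}_{h}$ with $q = 0$ maps to $\b{X}_{h_{j}}$, which
equals $\rq{X}_{h_{j}}$ by Condition~(c). This proves the claim. It
follows that $Z_{h} = \b{Z}_{h}/H$ is affine.

For every $\lambda$, the set $Z_{h}$ contains $U \cap X_{h_{j}}$ and
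all points $z \in E$ with $\varrho(z) \in X_{h_{j}}$. For general
$\lambda$, it also contains any prescribed finite subset of $W
\setminus U$, since the $g_{l}$ have no common zero there. Given $k$
points of $Z$, we choose first $j$ and then $\lambda$, and obtain an
affine set $Z_{h}$ containing them. So $Z$ is $k$-divisorial under the
first hypothesis of~iii). Under the second one, $Z$ is covered by
affine sets $Z_{h}$ with sections $h$ of a single line bundle. This
bundle is ample, and $Z$ is quasiprojective.

In the situation of~iv), the algebra $C$ is $G$-stable, and $G$
preserves the grading and fixes the $T_{i}$. Thus $G$ acts on $\rq{Z}$
and on $Z$ as required. \qed

\section{Ambient spaces containing an affine space}\label{hypersurfaces}

To apply Theorem~\ref{extension}, we need frames with small cores and
good embeddings of these cores. The following two lemmas provide them.

\begin{lemma}\label{frames}
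Let $D_{1}, \ldots, D_{p}$ be effective Cartier divisors on a variety
$X$ whose complements form an affine cover, and let $X^{\circ}$ be the
intersection of these complements. Let $U \subset X^{\circ}$ be a
nonempty principal open subset, and let $L_{1}, \ldots, L_{s}$ be line
bundles on $X$ that are trivial on $U$. Then $U$ is the core of a
frame to which all $L_{j}$ belong.
\end{lemma}

\proof Write $U = X^{\circ}_{f}$. For large $m$, the Cartier divisor
$D_{0} := {\rm div}(f) + m(D_{1} + \ldots + D_{p})$ is effective with
support $X \setminus U$. A trivialization of $L_{j}$ on $U$ gives
$L_{j} \cong \OO_{X}(D'_{j})$ with $D'_{j}$ supported in $X \setminus
U$. For large $m'$, also $D_{p+j} := D'_{j} + m'D_{0}$ is effective
with support $X \setminus U$. Then $(D_{0}, \ldots, D_{p+s})$ is the
desired frame. \qed

\medskip

The next statement is a variant of a result of Jelonek~\cite{Je}. We
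give the short proof, because we need the form of the equation.

\begin{lemma}\label{model}
Let $Q$ be an affine variety of dimension $m$. Every nonempty open
subset of $Q$ contains a nonempty principal open subset $Q'$ of $Q$
such that
$$ \OO(Q') \cong \KK[x_{1}, \ldots, x_{m}, w]/(g), \qquad g(x,0) = 1.$$
\end{lemma}

\proof Choose a separating transcendence basis $x_{1}, \ldots, x_{m}$
of $\KK(Q)$ and a nonzero primitive element $z$. After multiplying $z$
with a polynomial in $x$, its minimal polynomial is
$$ F = z^{d} + a_{1}z^{d-1} + \ldots + a_{d}, \qquad
a_{i} \in \KK[x], \quad a_{d} \ne 0. $$
The hypersurface $Y \subset \KK^{m+1}$ defined by $F$ is birational to
$Q$, so $Y$ and $Q$ have a common nonempty principal open subset. As
$Y$ is finite over $\KK^{m}$, every nonempty open subset of $Y$
contains some $Y_{\delta}$ with $0 \ne \delta \in \KK[x]$. So we find
such a $\delta$, divisible by $a_{d}$, for which $Q' := Y_{\delta}$ is
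a principal open subset of $Q$ inside the given open set. Note that
$z$ is a unit on $Q'$. Put
$$ g := 1 + a_{1}\delta w + a_{2}(\delta w)^{2} + \ldots +
a_{d}(\delta w)^{d}. $$
Then $\delta w$ is a unit modulo $g$, and the substitution $z =
1/(\delta w)$ identifies $\KK[x,w]/(g)$ with $\OO(Y_{\delta})$. \qed

\begin{theorem}\label{hyper}
Let $X$ be a divisorial variety of dimension $n$. Then $X$ is a
Cartier divisor in a divisorial variety $Z$ that contains $\KK^{n+1}$
as a dense open subset. One can achieve moreover:
\begin{enumerate}
\item If $X$ is smooth, quasiprojective, or $k$-divisorial for a given
  $k$, then so is $Z$.
\item If $X$ is smooth and a torus $G$ acts on it, then this action
  extends to $Z$, and $G$ acts by diagonal matrices on $\KK^{n+1}$.
\end{enumerate}
\end{theorem}

\proof If $X$ is quasiprojective, fix an ample line bundle $L_{1}$. If
it is $k$-divisorial but not quasiprojective, fix finitely many line
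bundles $L_{j}$ with sections $h_{j}$ such that the $X_{h_{j}}$ are
affine and any $k$ points lie in one of them.

Choose $X^{\circ}$ as in Lemma~\ref{frames}. Lemma~\ref{model}
provides a principal open subset $U \subset X^{\circ}$ on which all
$L_{j}$ are trivial and which is a closed hypersurface of $W :=
\KK^{n+1}$. Now Lemma~\ref{frames} and Theorem~\ref{extension} give
all assertions except~ii).

In the situation of~ii), we choose $U$ more carefully. By
Sumihiro~\cite{Su}, $X$ has a finite cover by invariant affine open
sets. Their complements are supports of divisors, which are Cartier
since $X$ is smooth. So $X^{\circ}$ may be taken invariant.

The weights of the homogeneous rational functions on $X$ form a
lattice. Pick homogeneous rational functions $y_{1}, \ldots, y_{s}$
whose weights are a basis of it. They are units on some invariant
principal open subset $X' \subset X^{\circ}$. Then we have
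$$ X' \; \cong \; Q \times (\KK^{*})^{s}, \qquad
Q := \Spec(\OO(X')^{G}), $$
with coordinates $y_{i}$ on the second factor. Since $Q$ is smooth,
every line bundle on $X'$ comes from $Q$. Thus Lemma~\ref{model}
yields a principal open subset $Q' \subset Q$, with an equation
$g(x,w)$, such that the $L_{j}$ are trivial on $U := Q' \times
(\KK^{*})^{s}$.

Consider $W := \KK^{n+1}$ with coordinates $x_{1}, \ldots, x_{n-s}, u,
y_{1}, \ldots, y_{s}$. Let $G$ act diagonally, with the given weights
on the $y_{i}$ and such that the $x_{i}$ and $uy_{1} \cdots y_{s}$ are
invariant. Because of $g(x,0) = 1$, the product $uy_{1} \cdots y_{s}$
is a unit modulo the invariant polynomial $g(x, uy_{1} \cdots y_{s})$.
Hence the zero scheme of this polynomial is equivariantly isomorphic
to $U$.

The divisors of the frame given by Lemma~\ref{frames} are supported in
the invariant set $X \setminus U$. As $X$ is smooth and $G$ is
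connected, they are invariant. So Theorem~\ref{extension}~iv) applies.
\qed

\begin{remark}
The variety $Z$ is the disjoint union of $\KK^{n+1}$ and a line bundle
over the divisor $D_{0} \subset X$. The normal bundle of $X$ in $Z$ is
$\OO_{X}(-ND_{0})$. One cannot ask for $X$ to be an ample divisor
instead: by Sommese~\cite{So}, a complex abelian variety of dimension
at least two is not an ample divisor in any projective manifold.
\end{remark}

Other choices of $W$ in Theorem~\ref{extension} lead to the following
two results.

\begin{corollary}\label{birat}
Let $X$ and $Y$ be smooth varieties such that $X$ is birational to a
closed subvariety $X' \subset Y$. Then $X$ is a closed subvariety of a
smooth variety $Z$ birational to $Y$. If $X$ is quasiprojective or
$k$-divisorial, then $Z$ can be chosen with the same property.
\end{corollary}

\proof Let $c$ be the codimension of $X'$. For $c = 0$ take $Z := X$.
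Otherwise, choose an affine open $W' \subset Y$ such that $V := X'
\cap W'$ is nonempty, is isomorphic to an open subset of $X$, and has
an ideal generated by $c$ functions. Take $X^{\circ}$ and the $L_{j}$
as in the preceding proof. There is a nonempty open $U \subset V \cap
X^{\circ}$ that trivializes the $L_{j}$ and is principal both in $V$
and in $X^{\circ}$. Then $U = V \cap W$ for a principal open subset $W
\subset W'$. Apply Lemma~\ref{frames} and Theorem~\ref{extension}.
\qed

\begin{corollary}\label{isolated}
Let $X$ be a quasiprojective variety of dimension $n$ with only
finitely many singular points, all of them complete intersection
singularities. For $m > n$, the following statements are equivalent:
\begin{enumerate}
\item All tangent spaces of $X$ have dimension at most $m$.
\item $X$ is a closed subvariety of a smooth quasiprojective rational
  variety of dimension $m$.
\end{enumerate}
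\end{corollary}

\proof Only ``i)$\Rightarrow$ii)'' needs an argument. Let $S \subset
X$ be a nonempty finite set containing the singular points. In
Lemma~\ref{frames}, we can take the $D_{i}$ ample and disjoint from
$S$. Embed $X^{\circ}$ into some $\KK^{M}$ with $M > m$.

Let $\varphi \colon X^{\circ} \to \KK^{m}$ be a general linear
projection. Its center has codimension $m$ in the hyperplane at
infinity. So it avoids the closure of $X^{\circ}$, the directions of
the secants through the points of $S$, and the tangent directions at
these points, because all these sets have dimension less than $m$.
Hence $\varphi$ is finite, and for $x \in S$ its fibre over
$\varphi(x)$ is the reduced point $x$. Thus $\varphi$ is a closed
embedding over a neighbourhood of $\varphi(S)$.

At each point of $\varphi(S)$, the ideal of the image is generated by
$m-n$ elements. By the Chinese Remainder Theorem, the same $m-n$
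functions can be used at all these points. So there is a principal
open neighbourhood $W$ of $\varphi(S)$ in which $U :=
\varphi^{-1}(W)$ is a closed subvariety defined by $m-n$ equations.
Since $X$ is smooth outside $U$, Lemma~\ref{frames} and
Theorem~\ref{extension} give the assertion. \qed

\section{Complete ambient spaces}\label{complete}

In this section $\KK$ has characteristic zero, so that we may use
projective and equivariant resolution of singularities, leaving the
smooth locus unchanged; see~\cite{Ko}. To complete our ambient spaces
without losing $k$-divisoriality, we need the following statement. For
$k = 2$ it can be deduced from~\cite[Corollary~5.5]{Ha}.

\begin{proposition}\label{completion}
Every smooth $k$-divisorial variety $Z$ is an open subset of a smooth
complete $k$-divisorial variety.
\end{proposition}

\proof Choose finitely many affine open sets $Z_{i} \subset Z$ such
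that any $k$ points lie in one of them, and put $F_{i} := Z \setminus
Z_{i}$. Let $Z'$ be a Nagata completion of $Z$, and let $F'_{i}$ be
the closure of $F_{i}$ in $Z'$. We first arrange that, for every set
$J$ of indices,
\begin{equation}\label{nerve}
\bigcap_{i \in J} F_{i} = \emptyset \quad \Longrightarrow \quad
\bigcap_{i \in J} F'_{i} = \emptyset .
\end{equation}
Given $J$ as on the left, blow up the sum of the ideal sheaves of the
$F'_{i}$, $i \in J$. This does not change $Z$. Near any point of the
blow-up, the pulled back sum is generated by one function coming from
the ideal of some $F'_{i}$ with $i \in J$. This function vanishes on
$F_{i}$ but has no zeroes in $Z$. So the point is not in the closure
of $F_{i}$. Treating all $J$ in turn, we obtain~(\ref{nerve}).

Now any $k$ points $z_{1}, \ldots, z_{k} \in Z'$ lie in one of the
open sets $V_{i} := Z' \setminus F'_{i}$. Indeed, by~(\ref{nerve})
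there is for each $j$ a point $z^{*}_{j} \in Z$ which lies in $F_{i}$
whenever $z_{j}$ lies in $F'_{i}$. If $Z_{i}$ contains all
$z^{*}_{j}$, then $V_{i}$ contains all $z_{j}$.

We use Chow's Lemma in the following form, see~\cite[5.7.14]{RG}
or~\cite[Corollary~2.6]{Con}: a variety with a dense quasiprojective
open subset becomes quasiprojective after blowing up a suitable closed
subscheme disjoint from this subset. Apply this to $Z_{i} = V_{i} \cap
Z \subset V_{i}$, and take the closures of the centers in $Z'$. They
are disjoint from $Z$. Blow up the product of their ideals and resolve
the singularities.

The result is a smooth completion $Z''$ of $Z$ in which the preimage
of each $V_{i}$ is quasiprojective. So any $k$ points of $Z''$ have a
common affine neighbourhood. As $Z''$ is smooth, the complement of
such a neighbourhood is the support of a Cartier divisor. \qed

\begin{corollary}\label{completecor}
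In Theorem~\ref{hyper} and Corollary~\ref{birat}, let $X$ be smooth
and complete. Then $Z$ can be chosen smooth and complete, and moreover
projective or $k$-divisorial if $X$ has this property. In
Theorem~\ref{hyper}~ii), the $G$-variety $Z$ can be chosen smooth and
complete, and projective if $X$ is projective.
\end{corollary}

\proof Being complete, $X$ stays closed in every completion of $Z$. If
$Z$ is quasiprojective, resolve a projective closure. Otherwise use
Proposition~\ref{completion}. In the equivariant case, $Z$ has an
equivariant completion, which can be taken projective if $Z$ is
quasiprojective, see~\cite[Theorems~1 and~3]{Su}. Resolve it
equivariantly. \qed

\section{Toric ambient spaces}\label{toric}

From now on $\KK = \CC$. We determine the smooth toric varieties that
contain all smooth projective varieties of dimension $n$. For the
basic facts on toric varieties we refer to~\cite{Fu1}. For a ray
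$\varrho$ of a fan, $v_{\varrho}$ denotes its primitive lattice vector
and $D_{\varrho}$ the corresponding invariant prime divisor.

\begin{definition}
An {\it $n$-neighbourly relation} of a fan is a nonempty set $S$ of
rays together with positive integers $a_{\varrho}$, $\varrho \in S$,
such that $\sum a_{\varrho}v_{\varrho} = 0$ and any $n$ or fewer rays
of $S$ span a cone of the fan. Its {\it rank} is the dimension of the
linear span of $S$.
\end{definition}

Note that a nonempty set of rays admits a relation with positive
coefficients if and only if the cone it generates is a linear space.

Let $S$ be an $n$-neighbourly relation of rank $d$ of the fan of a
smooth toric variety $Y$. Removing all $D_{\varrho}$ with $\varrho
\notin S$ from $Y$ leaves the product of a torus and a smooth toric
variety $Y_{S}$ of dimension $d$, whose set of rays is $S$. The usual
dimension count for embeddings into projective space carries over to
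$Y_{S}$:

\begin{lemma}\label{general}
Let $X$ be a smooth projective variety of dimension $n$ with a very
ample line bundle $L$. If $d \ge 2n$, then there is an unramified
morphism $\varphi \colon X \to Y_{S}$ with
$\varphi^{*}\OO(D_{\varrho}) \cong L^{a_{\varrho}}$ that identifies
only finitely many pairs of distinct points. If $d \ge 2n+1$, then
$\varphi$ can be chosen to be a closed embedding.
\end{lemma}

\proof Consider Cox's presentation $p \colon \rq{Y} \to Y_{S}$,
see~\cite{Co}. It is a smooth morphism. Its source is an open subset
of $\CC^{S}$ containing all points with at most $n$ vanishing
coordinates. The relation $\sum a_{\varrho}v_{\varrho} = 0$ means that
$p$ is invariant under the action of $\CC^{*}$ with the weights
$a_{\varrho}$.

Let $V := \bigoplus_{\varrho \in S} \Gamma(X, L^{a_{\varrho}})$. For
$s$ in a dense open subset $V' \subset V$, no $n+1$ of the components
$s_{\varrho}$ have a common zero. Such an $s$ defines a morphism
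$\varphi_{s} := p \circ s \colon X \to Y_{S}$ with
$\varphi_{s}^{*}\OO(D_{\varrho}) \cong L^{a_{\varrho}}$.

Fix points $x \ne x'$ and trivialize $L$ near them. The evaluation map
$V \to \CC^{S} \times \CC^{S}$ is surjective, and $\rq{Y}
\times_{Y_{S}} \rq{Y}$ has codimension $d$ in the target. Hence the
triples $(s,x,x')$ with $s \in V'$, $x \ne x'$ and $\varphi_{s}(x) =
\varphi_{s}(x')$ form a set of dimension at most $\dim(V) + 2n - d$.

Similarly, for a nonzero tangent vector $\xi$ of $X$, taking the value
and the derivative along $\xi$ maps $V$ onto the tangent bundle of
$\CC^{S}$. There the kernel of $dp$ has codimension $d$. So the pairs
$(s,[\xi])$ with $d\varphi_{s}(\xi) = 0$ form a set of dimension at
most $\dim(V) + 2n - 1 - d$. A general $s$ is therefore as required.
\qed

\begin{theorem}\label{universal}
Let $Y$ be a smooth toric variety and $n \ge 2$. Then the following
statements are equivalent:
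\begin{enumerate}
\item Every smooth projective variety of dimension $n$ admits a closed
  embedding into $Y$.
\item $Y$ contains an abelian variety $A$ of dimension $n$ whose
  N\'eron--Severi group is generated by an ample class $\Theta$ with
  $\Theta^{n} > 3^{n}n!$.
\item The fan of some orbit closure of $Y$ has an $n$-neighbourly
  relation of rank at least $2n+1$.
\end{enumerate}
\end{theorem}

\proof Orbit closures of $Y$ are smooth toric varieties, so
``iii)$\Rightarrow$i)'' follows from Lemma~\ref{general}. For
``i)$\Rightarrow$ii)'', take a very general abelian variety with a
polarization $\Theta$ of type $(1, \ldots, 1, m)$, where $m > 3^{n}$.
Its N\'eron--Severi group is generated by $\Theta$, and $\Theta^{n} =
m \cdot n!$, see~\cite{BL}.

Assume~ii). Replacing $Y$ with the smallest orbit closure containing
$A$, we achieve that $A$ meets the dense orbit. Then each
$D_{\varrho}$ restricts to an effective divisor on $A$, of class
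$a_{\varrho}\Theta$ with an integer $a_{\varrho} \ge 0$. Let $S$ be
the set of rays with $a_{\varrho} > 0$. It is nonempty, since $A$ is
not contained in a torus.

For every character $u$, the divisor $\sum \langle u, v_{\varrho}
\rangle D_{\varrho}$ is principal, whence $\sum
a_{\varrho}v_{\varrho} = 0$. Any $n$ or fewer ample divisors on $A$
have a common point, so any $n$ or fewer rays of $S$ span a cone. Thus
$S$ is an $n$-neighbourly relation. Let $d$ be its rank. The variety
$A$ is complete and avoids the $D_{\varrho}$ with $\varrho \notin S$,
so it embeds into $Y_{S}$. It remains to show $d \ge 2n+1$.

The rays of a cone are linearly independent, so $S$ has more than $n$
elements. Hence the $n$-th elementary symmetric function $e$ of the
numbers $a_{\varrho}$ is positive. The total Chern class of $Y_{S}$ is
$\prod (1 + D_{\varrho})$, and the tangent bundle of $A$ is trivial.
For the normal bundle $\mathcal{N}$ of $A$ in $Y_{S}$ we obtain
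$$ \deg c_{n}(\mathcal{N}) = e \, \Theta^{n} > 0. $$
So $\mathcal{N}$ has rank at least $n$, that is, $d \ge 2n$.

Suppose $d = 2n$, and choose a smooth toric completion $Y'$ of
$Y_{S}$. The self-intersection formula gives $[A]^{2} = e\,\Theta^{n}$
in $Y'$. We compare $A$ with a second abelian variety. Let $A_{0}$ be
principally polarized of dimension $n$, and let $L$ be three times its
polarization. Then $L$ is very ample and $L^{n} = 3^{n}n!$. Take
$\varphi \colon A_{0} \to Y_{S}$ as in Lemma~\ref{general}, and set
$$ \varepsilon := L^{n}/\Theta^{n} < 1. $$

Every product of $n$ invariant prime divisors of $Y'$ has on
$\varphi_{*}[A_{0}]$ exactly $\varepsilon$ times its degree on $[A]$.
Indeed, both degrees vanish if one of the factors is disjoint from
$Y_{S}$, and otherwise they are the same product of numbers
$a_{\varrho}$ multiplied by $L^{n}$ and $\Theta^{n}$ respectively.
The invariant divisors generate the Chow ring of $Y'$. So
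$\varphi_{*}[A_{0}]$ is numerically equivalent to $\varepsilon [A]$.

By the double point formula~\cite[Theorem~9.3]{Fu2}, the double point
class of $\varphi$ has degree
$$ (\varphi_{*}[A_{0}])^{2} - \deg c_{n}(\varphi^{*}T_{Y'})
\; = \; \varepsilon^{2} e\,\Theta^{n} - \varepsilon\, e\,\Theta^{n}
\; < \; 0. $$
But $\varphi$ is unramified and has only finitely many double points.
So this degree is the number of ordered pairs of distinct points with
the same image, counted with positive multiplicities. This is a
contradiction. \qed

\begin{corollary}
For every $n \ge 2$ there is an abelian variety of dimension $n$ that
admits no closed embedding into a smooth toric variety of dimension at
most $2n$. \qed
\end{corollary}

By Corollary~\ref{completecor}, the same abelian variety is a
hypersurface in a smooth projective compactification of $\CC^{n+1}$.

\begin{example}
In the fan of $\PP^{d_{1}} \times \ldots \times \PP^{d_{s}}$, a
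relation with positive coefficients uses either all or none of the
rays of each factor. It is $n$-neighbourly if and only if each factor
used has dimension at least $n$. So this product contains all smooth
projective varieties of dimension $n \ge 2$ if and only if
$$ \sum_{d_{i} \ge n} d_{i} \; \ge \; 2n+1. $$
For instance, every smooth projective surface lies in $\PP^{2} \times
\PP^{3}$, but some lie in none of the varieties $\PP^{4} \times
(\PP^{1})^{m}$.
\end{example}

\end{document}
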